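# Kazama–Suzuki cosets of type A: all equivalences, and strong rationality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu proved that the conformal nets of the Grassmannian Kazama–Suzuki cosets $G(m,n,k)$ and $G(k,n,m)$ are isomorphic. We extend this to all partial flag manifolds of $SU(N)$ and to the vertex superalgebras, and we prove the converse: two such models are isomorphic exactly when their parameters differ by a permutation. We also prove that all these models are strongly rational. The main tool is a new finiteness theorem: every finite-index unitary conformal subalgebra of an even free fermion algebra is $C_2$-cofinite.

## 1. Introduction

Let $\mathbf n=(n_0,n_1,\dots,n_s)$ be positive integers, with $s\ge2$, and put $N=n_1+\dots+n_s$. Let $\mathfrak l\subset\mathfrak{sl}_N$ be the block diagonal subalgebra with blocks $n_1,\dots,n_s$, and let $\mathfrak p$ be its orthogonal complement. Write $F(\mathfrak p)$ for the free fermion vertex superalgebra on $\mathfrak p$. The Kazama–Suzuki algebra [KS] at level $n_0$ is the commutant
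$$K(\mathbf n)=\operatorname{Com}\big(\widehat{\mathfrak l},\ L_{n_0}(\mathfrak{sl}_N)\otimes F(\mathfrak p)\big).$$
Let $V(\mathbf n)$ be its even part. Let $\mathcal A(\mathbf n)$ be the coset conformal net of
$$S\big(U(n_1)\times\dots\times U(n_s)\big)\subset SU(N)_{n_0}\times Spin(\dim\mathfrak p)_1 .$$
Thus Xu's $\mathcal A(G(m,n,k))$ is $\mathcal A(k,m,n)$.

A vertex operator algebra (VOA) $W$ is *$C_2$-cofinite* if $C_2(W)=\operatorname{span}\{u_{(-j)}v: u,v\in W,\ j\ge2\}$ has finite codimension. It is *strongly rational* if it is also simple, of CFT type, self-contragredient and rational.

### Previous results

*Equivalences.* Kazama and Suzuki suggested that $G(m,n,k)$ is symmetric in $m,n,k$. Naculich and Schnitzer [NS] matched primary fields and modular data under certain conditions. Xu [X0, Theorem 3.7] proved that the nets are isomorphic. Eberhardt and Procházka [EP] later described these models as gluings of three bosonic Grassmannian algebras. Creutzig, Kovalchuk, Linshaw, Song and Suh [CKLSS] proved dualities for $N=2$ $Y$-algebras, a family that includes the projective space models. I know of no earlier determination of all isomorphisms, even among Grassmannian models.

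*Rationality.* The Grassmannian nets are completely rational [X0, Lo]. This controls only unitary representations, and it is not known to imply rationality of the VOA. The recent general comparison theorem [OAI] goes in the opposite direction, from VOAs to nets.

Arakawa, Creutzig and Linshaw [ACL, Corollary 14.1] proved strong rationality for projective spaces, that is, for $G(1,n,k)$. The modules in that case are described in [CKLSS]. For general cosets, McRae [McR] reduced strong rationality to $C_2$-cofiniteness, which he lists as open. The analogous problem for finite group orbifolds was recently solved by Riesen [Ri], following the solvable case [CM].

I also recall a preprint of Miyamoto, *$C_2$-cofiniteness of commutant subVOA*, announcing a general cofiniteness theorem for commutants. I know of no published version, and nothing here depends on it.

### New results

**Theorem A.** *Let $\mathbf n$ and $\mathbf n'$ be tuples of positive integers, each of length at least three.*

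1. *The following are equivalent:*
   - *(a) $\mathbf n'$ is a permutation of $\mathbf n$;*
   - *(b) $K(\mathbf n)\cong K(\mathbf n')$ as unitary vertex operator superalgebras;*
   - *(c) $V(\mathbf n)\cong V(\mathbf n')$ as VOAs;*
   - *(d) $\mathcal A(\mathbf n)\cong\mathcal A(\mathbf n')$ as conformal nets.*
2. *$V(\mathbf n)$ is strongly rational.*

Xu's theorem is (a)⇒(d) for triples. Our proof of (a)⇒(b) is a short extension of his Fock space idea. The substantial new statements are the converse and part 2. Part 2 rests on the following theorem.

**Theorem B.** *Let $F$ be the vertex superalgebra of finitely many real free fermions. Let $W$ be a unitary subalgebra of its even part $F^{\rm ev}$ that contains the conformal vector. If the net of $W$ has finite Jones index in the fermion net, then $W$ is $C_2$-cofinite.*

It also settles the diagonal Goddard–Kent–Olive cosets of type A at all positive integer levels.

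**Corollary C.** *For $n\ge2$ and positive integers $k_1,\dots,k_s$, the commutant of $L_{k_1+\dots+k_s}(\mathfrak{sl}_n)$ in $\bigotimes_jL_{k_j}(\mathfrak{sl}_n)$ is strongly rational.*

## 2. Results used

We take $L_k(\mathfrak{sl}_1)=\mathbb C$. Besides standard facts on free fermions and subfactors, we use the following results.

**(R1) Level-rank duality** [Fr; PS, §10.6]. In the fermion algebra on $(\mathbb C^a\otimes\mathbb C^{b*})\oplus(\mathbb C^b\otimes\mathbb C^{a*})$, the commutant of $\widehat{\mathfrak{gl}}_a$ is $L_a(\mathfrak{sl}_b)$. The subalgebra generated by $L_b(\mathfrak{sl}_a)\otimes L_a(\mathfrak{sl}_b)$ and the charge current contains the conformal vector.

**(R2) VOAs and nets** [CKLW, §§6–9]. Unitary affine VOAs, their tensor products, and unitary subalgebras of these are strongly local, so they define conformal nets. This construction respects inclusions and tensor products, and it takes commutants to coset nets. Two strongly local VOAs are isomorphic if and only if their nets are.

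In particular, $\mathcal A(\mathbf n)$ is the net of $V(\mathbf n)$. A commutant depends only on the conformal vector of the subalgebra, so replacing abelian currents by a lattice extension does not change it.

**(R3) Finite index.** Tensor products of the nets of $L_k(\mathfrak{sl}_n)$ and of rank one even positive lattices are completely rational [X2, DX]. An irreducible local extension of a completely rational net has finite index [KL, Proposition 2.3]. This applies in particular to conformal inclusions. Finally, the diagonal inclusion $SU(n)_{k_1+\dots+k_s}\subset\prod_jSU(n)_{k_j}$ is cofinite: the diagonal subnet and its coset together generate a subnet of finite index [X1, Corollary 3.1].

**(R4) Extensions** [HKL]. Suppose $U_0$ is strongly rational and all its simple modules other than $U_0$ have positive lowest weight. Then every simple conformal extension of $U_0$ of CFT type is strongly rational.

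**(R5) Cosets** [McR, Main Theorem 5]. Let $U\subset A$ be strongly rational VOAs, where the conformal vector of $U$ lies in $A_2$ and is killed by $L_1$. Suppose $U$ equals its double commutant. If $\operatorname{Com}(U,A)$ is $C_2$-cofinite, then it is strongly rational.

## 3. The symmetric model

Put $\kappa=n_0+\dots+n_s$, and decompose $\mathfrak{gl}_\kappa=\mathfrak h\oplus\mathfrak q$, where
$$\mathfrak h=\bigoplus_{i=0}^s\mathfrak{gl}_{n_i},\qquad \mathfrak q=\bigoplus_{i\ne j}E_{ij},\qquad E_{ij}=\mathbb C^{n_i}\otimes\mathbb C^{n_j*}.$$
The map $\mathfrak h\to\mathfrak{so}(\mathfrak q)$ defines currents in $F(\mathfrak q)$. We claim that
$$K(\mathbf n)=\operatorname{Com}\big(\widehat{\mathfrak h},F(\mathfrak q)\big).\tag{3.1}$$

Indeed, $\mathfrak q=\mathfrak p\oplus\bigoplus_{j\ge1}(E_{0j}\oplus E_{j0})$. By (R1), the commutant of $\widehat{\mathfrak{gl}}_{n_0}$ in $F(\mathfrak q)$ is $L_{n_0}(\mathfrak{sl}_N)\otimes F(\mathfrak p)$. Moreover $\mathfrak h=\mathfrak{gl}_{n_0}\oplus\mathfrak l\oplus\mathbb C1$, and the identity matrix gives the zero current. This proves (3.1).

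Conjugation by a block permutation matrix identifies the right sides of (3.1) for permuted tuples, and it does so unitarily. This proves (a)⇒(b). The implication (b)⇒(c) is trivial, and (c)⇔(d) is (R2).

We now fix notation for §§4 and 6. Regard $0,\dots,s$ as the vertices of a complete graph. The edge $\{i,j\}$ carries the fermion algebra $F(E_{ij}\oplus E_{ji})$, with matrices of fermions $\psi_{ij},\psi_{ji}$ and charge current $J_{ij}=-J_{ji}$. The $J_{ij}$ with $i<j$ are orthogonal, and $J_{ij}$ has square length $n_in_j$.

Let $\mathfrak t$ be their span. The centre of $\mathfrak h$ maps onto the $s$-dimensional subspace $\mathfrak t_1=\operatorname{span}_i\{\sum_jJ_{ij}\}$. Let $\mathfrak t_0$ be the orthogonal complement of $\mathfrak t_1$ in $\mathfrak t$. At each vertex put
$$B_i=\bigotimes_{j\ne i}L_{n_j}(\mathfrak{sl}_{n_i}),\qquad D_i=\operatorname{Com}\big(L_{\kappa-n_i}(\mathfrak{sl}_{n_i}),B_i\big).$$
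The $B_i$ commute with each other and with $\mathfrak t$. By (R1), the $B_i$ and $\mathfrak t$ generate a subalgebra $B^\circ$ containing the conformal vector of every edge.

## 4. The algebra determines the parameters

We prove (c)⇒(a). Write $V=V(\mathbf n)$.

The $E_{ij}$ are pairwise non-isomorphic simple $\mathfrak h$-modules, and $E_{ij}^*=E_{ji}$. So the $\mathfrak h$-invariants of weight one in $F(\mathfrak q)$ form $\mathfrak t$, and $V_1=\mathfrak t_0$. Since $\dim\mathfrak t_0=\binom s2$, the algebra $V$ determines $s$.

### 4.1. The case $s=2$

By the first fundamental theorem of invariant theory, the $\mathfrak h$-invariants of weight two in $F(\mathfrak q)$ are spanned by
$$\operatorname{tr}(\psi_{ij}\partial\psi_{ji}),\qquad \operatorname{tr}(\psi_{ij}\psi_{ji})\operatorname{tr}(\psi_{kl}\psi_{lk}),\qquad \operatorname{tr}(\psi_{ij}\psi_{ji}\psi_{ik}\psi_{ki}).$$
Here we used that a closed path of length four in a triangle revisits a vertex after two steps.

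Vectors of the first kind are combinations of $\partial J_{ij}$ and the conformal vector of the edge. Modulo these, the other vectors are sums of normally ordered products of two currents of $B^\circ$. Hence all these invariants lie in $B^\circ$.

Let $G$ be the weight two subspace of $\operatorname{Com}(V_1,V)$. It follows that $G=(D_0\otimes D_1\otimes D_2)_2$. Each $D_i$ has zero weight one space, and $D_i=\mathbb C$ if $n_i=1$.

If $n_i>1$, the $\mathfrak{sl}_{n_i}$-invariants of weight two in $B_i$ are spanned by the two Sugawara vectors and the mixed Casimir vector. Annihilation by the first modes of the diagonal currents determines the first two coefficients from the third. So $(D_i)_2$ is spanned by the conformal vector $\omega_i$ of $D_i$.

The nonzero vectors $\omega_i/2$ are therefore the primitive idempotents of $G$ under the product $u_{(1)}v$. So $V$ determines the multiset of central charges $\{c_0,c_1,c_2\}$ of the $D_i$, where $c_i=0$ if $n_i=1$. It also determines its own central charge $3\gamma$, where $\gamma=n_0n_1n_2/\kappa$. For $\{i,j,k\}=\{0,1,2\}$, the Sugawara formula gives
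$$c_i=\frac{(n_i^2-1)\,n_jn_k\,(\kappa+n_i)}{(n_i+n_j)(n_i+n_k)\,\kappa}
=\gamma\,\frac{n_i^2-1}{n_i^2+\gamma}\Big(1+\frac{n_i}{\kappa}\Big).$$
For fixed $\gamma$, the last expression is strictly increasing in $n_i\ge1$ and non-increasing in $\kappa$.

Suppose two triples, each sorted increasingly, have the same invariants. Then $c_i=c_i'$ for every $i$. We may assume $\kappa'\ge\kappa$, and then monotonicity gives $n_i'\ge n_i$ for every $i$. But $1/\gamma=\sum_{i<j}1/(n_in_j)$ is the same for both triples. Hence $\mathbf n=\mathbf n'$.

### 4.2. The case $s\ge3$

The zero modes of the $J_{ij}$ grade $V$ by antisymmetric integer arrays $q=(q_{ij})$. Only *flows* occur, meaning arrays with $\sum_jq_{ij}=0$ for every $i$. The space $Z$ of complex flows is $V_1^*$. The form on $Z$ dual to the form $u_{(1)}v$ on $V_1$ is
$$(q,q')=\sum_{i<j}x_ix_j\,q_{ij}q'_{ij},\qquad x_i=1/n_i .$$

Let $Q$ be the set of nonzero weights of $V_1$ on $V_2$. We claim that $Q$ is the set of oriented 4-cycles. A weight on $V_2$ is an integral flow for which $\sum_{i<j}|q_{ij}|$ is even and at most four, so it is zero or a 4-cycle.

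Conversely, for distinct $i,j,k,l$, the vector $\operatorname{tr}(\psi_{ij}\psi_{jk}\psi_{kl}\psi_{li})$ is nonzero and $\mathfrak h$-invariant. A positive mode of an $\mathfrak h$-current could act on it only by removing two fermions from the same edge. So these modes kill it, and it lies in $V_2$. This proves the claim.

Let $(q,q')_0=\sum_{i<j}q_{ij}q'_{ij}$ be the unweighted form. We have $Z=\bigwedge^2Z'$, where $Z'=\{u\in\mathbb C^{s+1}:\sum u_i=0\}$, and $Z$ is an irreducible $S_{s+1}$-module. By Schur's lemma, $\sum_{q\in Q}q\otimes q$ is a nonzero multiple of the inverse of $(\ ,\ )_0$. The normalization is fixed by $(q,q)_0=4$ on $Q$. Thus $V$ determines both forms.

*The multiset $\{x_ix_j\}_{i<j}$ is determined.*

- Suppose $s\ge4$. Distinct unoriented 4-cycles share at most two edges. So $(q,q')_0=1$ exactly when $q,q'\in Q$ share a single edge $\{i,j\}$, with the same orientation. In that case $(q,q')=x_ix_j$. Such pairs exist, for example $0123$ and $0142$. By symmetry, every edge arises from the same number of them.
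- Suppose $s=3$. Then $Q=\{\pm q_1,\pm q_2,\pm q_3\}$, where $q_a$ omits the $a$-th perfect matching. Let $\sigma_a$ be the sum of the two numbers $x_ix_j$ belonging to that matching. For $\{a,b,c\}=\{1,2,3\}$ we have $(q_a,q_a)=\sigma_b+\sigma_c$. Also $|(q_a,q_b)|$ is the absolute difference of the two numbers belonging to matching $c$. This determines all six numbers.

*The sum $\kappa$ is determined.* The two forms on $Z$ are the exterior squares of the forms $\sum x_iu_iv_i$ and $\sum u_iv_i$ on $Z'$. Computing in the basis $e_i-e_0$, the ratio of their determinants on $Z'$ is $\kappa\prod_ix_i/(s+1)$. The ratio on $Z$ is the $(s-1)$-th power of this positive number. Since $\prod_ix_i$ is known from the previous step, so is $\kappa$.

Now put $p_m=\sum_in_i^m$. We know $p_1=\kappa$, and
$$p_{2m}=p_m^2-2\sum_{i<j}(n_in_j)^m.$$
So we know every $p_{2^j}$. Their growth determines the largest $n_i$ and its multiplicity. Subtracting these terms and repeating recovers the multiset $\{n_i\}$. This proves Theorem A(1). ∎

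## 5. Proof of Theorem B

The notation of this section is independent of §§3–4.

If $W$ is not $C_2$-cofinite, we obtain primary vectors of arbitrarily large energy $E$ orthogonal to $C_2(W)$, possibly after replacing $W$ by $W\otimes W$. We study them at the length scale $E^{-1/2}$. At that scale, removing much energy leaves a vector almost orthogonal to $W$. Finite index, however, lets us return to $W$ at a bounded energy cost. These two facts contradict each other.

The strategy is inspired by the use of finite index in the study of thermal states [CLTW]. Lemma 2 uses a special case of the quantum energy inequality [FH], which we prove directly. Lemma 4 uses the idea of implementing the flip locally [DL].

### 5.1. Set-up and reduction

Let $\mathcal H$ be the Hilbert completion of $F$, with vacuum $\Omega$. The modes $\psi^a_r$, for $1\le a\le d$ and $r\in\mathbb Z+\frac12$, satisfy
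$$\{\psi^a_r,\psi^b_{r'}\}=\delta_{ab}\delta_{r+r',0},\qquad(\psi_r^a)^*=\psi^a_{-r},$$
$$L_m=\tfrac12\sum_{a,r}r:\!\psi^a_{m-r}\psi^a_r\!:,\qquad[L_m,\psi^a_r]=-(r+\tfrac m2)\psi^a_{r+m}.$$
The anticommutation relations give
$$\Big\|\sum_rc_r\psi^a_r\Big\|\le\Big(\sum_r|c_r|^2\Big)^{1/2}.\tag{5.1}$$

For $g\in L^2(-\pi,\pi)$, put $\psi^a[g]=\sum_rg_r\psi_r^a$, where $g_r=(2\pi)^{-1/2}\int g(\theta)e^{-ir\theta}d\theta$. Let $\mathcal F(\alpha)$ be the von Neumann algebra generated by the $\psi^a[g]$ with $g$ supported in $(-\alpha,\alpha)$. It supercommutes with fermions supported outside that interval.

Let $P$ be the orthogonal projection onto $\overline W$. By unitarity, $P$ commutes with the vertex operators of $W$. Hence it commutes with the $L_m$ and with the Möbius group. Skew symmetry then gives
$$P(v_{(j)}u)=(Pv)_{(j)}u\qquad(v\in F,\ u\in W).\tag{5.2}$$

The operator $P$ is the Jones projection for the local algebra of $W$ inside $\mathcal F(\pi/2)$. Finite index gives a finite Pimsner–Popa basis [PP, Ko], that is, elements $y_1,\dots,y_q\in\mathcal F(\pi/2)$ with
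$$\sum_iy_i^*Py_i=1.\tag{5.3}$$
Taking the even part of (5.3), we may assume that each $y_i$ is even or odd.

**Proposition 1.** *The space $W/(C_2(W)+L_{-2}W)$ is finite-dimensional.*

*Proposition 1 implies Theorem B.* Let $R_W=W/C_2(W)$ be Zhu's graded commutative algebra, and let $\bar\omega$ be the class of the conformal vector. By Proposition 1 and induction on degree, $R_W$ is a finitely generated $\mathbb C[\bar\omega]$-module. In particular, its homogeneous pieces have bounded dimension.

The subalgebra $W\otimes W\subset F\otimes F$ also satisfies the hypotheses of Theorem B. So the homogeneous pieces of $R_{W\otimes W}=R_W\otimes R_W$ have bounded dimension too. If $\bar\omega$ were not nilpotent, the $n+1$ elements $\bar\omega^j\otimes\bar\omega^{n-j}$ would be independent and of the same degree, for every $n$. Hence $\bar\omega$ is nilpotent, and $R_W$ is finite-dimensional. ∎

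Suppose from now on that Proposition 1 fails. Then there are unit vectors $\phi\in W$, homogeneous of arbitrarily large weight $E$, that are orthogonal to $C_2(W)+L_{-2}W$. Since $L_{-1}W\subset C_2(W)$, they are killed by $L_1$ and $L_2$. Therefore
$$L_0\phi=E\phi,\qquad L_m\phi=0\quad(m>0),\qquad\phi\perp C_2(W).$$

Let $\ell$ be the power of two with $\ell^2/4<E\le\ell^2$. We fix a sequence of such vectors with $\ell\to\infty$, and all limits are taken along it. Constants $C$ are independent of $\ell$. Put
$$w^a_r=\|\psi^a_r\phi\|^2\in[0,1].$$
For fixed $a$, the vectors $\psi_r^a\phi$ are mutually orthogonal, because their energies differ.

### 5.2. Occupation numbers decay exponentially

**Lemma 2.** *For each $a$, we have $\sum_{r>0}e^{2r/\ell}w^a_r\le C\ell$.*

*Proof.* Put $\chi^b_r=\sum_{|j|\le\ell}\psi^b_{r+j}$ and $f_m=\max(2\ell+1-|m|,0)$. On finite energy vectors,
$$\sum_b\sum_{r>0}r\,(\chi^b_r)^*\chi^b_r=\sum_mf_mL_m+\frac d2\sum_{j=1}^\ell j^2 .$$
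To see this, note that the constant is the vacuum expectation of the left side. The normally ordered part of the left side is
$$\tfrac12\sum_b\sum_{|j|,|j'|\le\ell}\ \sum_r(r-j'):\!\psi^b_{j+j'-r}\psi^b_r\!:\ =\sum_{|j|,|j'|\le\ell}L_{j+j'},$$
because $\sum_r:\!\psi^b_{m-r}\psi^b_r\!:\,=0$ by antisymmetry. Consequently
$$\sum_mf_mL_m\ge-d\ell^3/2.\tag{5.4}$$

Apply (5.4) to $\xi=\sum_re^{r/\ell}\psi^a_r\phi$, where the sum is over all $r$. This is legitimate: the terms with $r>E$ vanish and the coefficients decay exponentially as $r\to-\infty$, so $\xi$ lies in the domain of every power of $L_0$.

Put $u_r=e^{2r/\ell}w_r^a$, $Z=\sum_ru_r>0$ and $M=Z^{-1}\sum_rru_r$. Since $\phi$ is primary, the commutation relations give
$$\|\xi\|^2=Z,\qquad\langle\xi,L_0\xi\rangle=(E-M)Z,\qquad\langle\xi,L_{\pm m}\xi\rangle=e^{-m/\ell}\big(\tfrac m2-M\big)Z\quad(m>0).$$
So (5.4) yields
$$M\sum_mf_me^{-|m|/\ell}\le f_0E+\tfrac12\sum_m|m|f_m+\tfrac d2\ell^3\le C\ell^3 .$$
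The sum on the left is at least $e^{-2}(2\ell+1)^2$. Hence $M\le c\ell$ for some constant $c>0$, which says that $\sum_r(r-c\ell)u_r\le0$. Using $w^a_r\le1$, we get
$$\ell\sum_{r\ge(c+1)\ell}u_r\le\sum_{r<c\ell}(c\ell-r)e^{2r/\ell}\le C\ell^2 .$$
The remaining terms, with $0<r<(c+1)\ell$, contribute at most $C\ell$ to $\sum_{r>0} u_r$. ∎

### 5.3. Lowering the energy leads out of $W$

For a function $f$ on $\mathbb R$, put
$$\psi^a_\ell(f)=\ell^{-1/2}\sum_rf(r/\ell)\,\psi^a_r .$$
If $f$ is piecewise continuous and rapidly decreasing, then (5.1) gives
$$\limsup_\ell\|\psi^a_\ell(f)\|\le\|f\|_{L^2}.\tag{5.5}$$

A *scaled polynomial* $X_\ell$ is a noncommutative polynomial in operators $\psi^a_\ell(f)$, where each $f$ is piecewise continuous with compact support. Both the polynomial and the functions are required to be independent of $\ell$.

Let $\Pi$ be the spectral projection of $L_0$ for $[0,E-\ell]$.

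**Lemma 3.** *For every scaled polynomial, $\|P\,\Pi X_\ell\phi\|\to0$.*

*Proof.* By (5.5), we may assume that the functions are continuous. By Wick's theorem, whose contractions are bounded in $\ell$, it suffices to treat normally ordered monomials. The constant monomial contributes nothing, since $\Pi\phi=0$.

Fix $k\ge1$ and indices $a_1,\dots,a_k$. For arbitrary functions $f_i$, define the finite sum
$$\Phi_\ell(f_1,\dots,f_k)=\ell^{-k/2}\sum_{r_1+\dots+r_k\ge\ell}\ \prod_if_i(r_i/\ell)\ :\!\psi^{a_1}_{r_1}\cdots\psi^{a_k}_{r_k}\!:\phi .$$
We must show that $P\Phi_\ell\to0$ when all $f_i\in C_c(\mathbb R)$.

*Step 1: a uniform bound.* Put $\|f\|_*=\sup_p|f(p)|e^{-|p|/(2k^2)}$. We claim that
$$\|\Phi_\ell(f_1,\dots,f_k)\|\le C\prod_i\|f_i\|_* .\tag{5.6}$$

Split each $f_i$ into its restrictions to the intervals $[j_i,j_i+1)$, for $j_i\in\mathbb Z$. A tuple $(j_i)$ contributes only if $\sum_i(j_i+1)>1$. In that case $J=\max_ij_i\ge0$, and every $j_i\ge-(k-1)(J+1)$. So for a given $J$ there are at most $(k(J+1))^k$ tuples, and all their intervals lie in $|p|\le k(J+1)$.

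Each piece is a pure creation or pure annihilation operator. By (5.1), its norm is at most the supremum of $|f_i|$ on its interval. In the normally ordered product, we may move a piece with $j_i=J$ to the far right, at the cost of a sign. By orthogonality and Lemma 2,
$$\|\psi^a_\ell(f1_{[J,J+1)})\phi\|\le Ce^{-J}\sup_{[J,J+1)}|f| .$$
The restriction $\sum r_i\ge\ell$ amounts to applying $\Pi$, which does not increase norms. So each tuple contributes at most $Ce^{-J}e^{(J+1)/2}\prod_i\|f_i\|_*$. Summing over the tuples and over $J$ proves (5.6).

*Step 2: polynomials.* Suppose the $f_i$ are polynomials. Write $\Phi_\ell=\sum_{m\ge\ell}O_m\phi$, where $O_m$ collects the terms with $\sum r_i=m$.

The vector $v=\psi^{a_1}_{-j_1-1/2}\cdots\psi^{a_k}_{-j_k-1/2}\Omega$ has weight $\Delta=k/2+\sum j_i$, and
$$v_{(\Delta-1-m)}=\sum_{r_1+\dots+r_k=-m}\ \prod_i\binom{-r_i-1/2}{j_i}:\!\psi^{a_1}_{r_1}\cdots\psi^{a_k}_{r_k}\!: .$$
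The binomial coefficients form a basis of the polynomials. So $O_m^*$ is a linear combination of these modes, with $j_i\le\deg f_i$.

Once $\ell\ge1+k/2+\sum\deg f_i$, all these modes have index $\Delta-1-m\le-2$. By (5.2), we then have $PO_m^*u\in C_2(W)$ for every $u\in W$. Hence
$$\langle u,O_m\phi\rangle=\langle PO_m^*u,\phi\rangle=0.$$
So $P\Phi_\ell=0$ for all large $\ell$.

*Step 3: approximation.* For $\eta>0$, the functions $p^je^{-\eta|p|}$ span a dense subspace of $C_0(\mathbb R)$. Indeed, suppose a finite measure $\mu$ annihilates them. Then the Fourier transform of $e^{-\eta|p|}\mu$ is analytic in a strip and has zero Taylor series at $0$, so $\mu=0$.

Thus every $f\in C_c(\mathbb R)$ is a limit of polynomials in the norm $\|\cdot\|_*$. Since (5.6) is uniform in $\ell$, the lemma follows from Step 2 by multilinearity. ∎

### 5.4. On short intervals, $\phi$ is close to the vacuum

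**Lemma 4.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $\ell$ and all $b\in\mathcal F(\delta/\ell)$,*
$$\|b\phi\|\le\|b\Omega\|+\varepsilon\|b\| .$$

*Proof.* Let $\Gamma$ be the parity operator. On $\mathcal H\otimes\mathcal H$ consider the fermions $\psi^a=\psi^a\otimes1$ and $\tilde\psi^a=\Gamma\otimes\psi^a$, and the current
$$J_m=i\sum_{a,r}\psi^a_r\tilde\psi^a_{m-r}.$$
Let $h=\sum h_me^{im\theta}$ be real and smooth, and put $J(h)=\sum h_mJ_m$. It is standard [CR, PS] that $J(h)$ is essentially self-adjoint on finite energy vectors, and that $R=e^{iJ(h)}$ satisfies
$$R\,\psi^a[g]\,R^*=\psi^a[g\cos h]+\tilde\psi^a[g\sin h].$$

Suppose $h=\pi/2$ on $(-\delta/\ell,\delta/\ell)$. If $b\in\mathcal F(\delta/\ell)$ has even and odd parts $b_\pm$, then
$$R(b\otimes1)R^*=1\otimes b_++\Gamma\otimes b_-.$$
Since $\phi$ is even, this operator sends $\phi\otimes\Omega$ to $\phi\otimes b\Omega$. Therefore
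$$\|b\phi\|\le\|b\Omega\|+\|b\|\,\|(R-1)(\phi\otimes\Omega)\|\le\|b\Omega\|+\|b\|\,\|J(h)(\phi\otimes\Omega)\| .$$

The vectors $J_m(\phi\otimes\Omega)$ are mutually orthogonal. By Lemma 2,
$$\|J_m(\phi\otimes\Omega)\|^2=\sum_a\sum_{r>m}w^a_r\le C(\ell+|m|).$$
Take $h(\theta)=H(\ell\theta)$ with $H\in C_c^\infty(\mathbb R)$ real. Passing from Riemann sums to the integral gives
$$\limsup_\ell\|J(h)(\phi\otimes\Omega)\|^2\le C\int(1+|p|)\,|\widehat H(p)|^2dp .$$

It remains to make this Sobolev $H^{1/2}$ norm small while keeping $H=\pi/2$ near $0$. Fix $H_0\in C_c^\infty(\mathbb R)$, real and equal to $\pi/2$ near $0$. The functions $H_0(jx)$, for $j\ge1$, are bounded in $H^{1/2}$ and tend to $0$ in $L^2$. So they tend to $0$ weakly in $H^{1/2}$. By Mazur's lemma, some finite convex combination $H$ of them has norm as small as we wish. This $H$ equals $\pi/2$ on some interval $(-\delta,\delta)$. ∎

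### 5.5. The contradiction

All the parameters below are fixed, in the order given, before $\ell\to\infty$.

**Step 1: an occupied window of modes.** We have $\sum_a\sum_{r>0}rw^a_r=E>\ell^2/4$. Choose powers of two $p_0<1<p_1$ so that, for large $\ell$, the modes with $r/\ell\notin[p_0,p_1)$ contribute at most $\ell^2/8$. This is possible by the bound $w^a_r\le1$ for small $r$, and by Lemma 2 for large $r$.

The mean of $w^a_r$ over the remaining pairs $(a,r)$ is then at least
$$\nu=1/(8dp_1^2).$$
Choose a power of two $\beta\le\nu p_0/4$, and cut $[p_0,p_1)$ into intervals of length $\beta$. After passing to a subsequence, there are a fixed index $a$ and a fixed one of these intervals, $\Sigma$, such that
$$\frac1{\beta\ell}\sum_{r/\ell\in\Sigma}w^a_r\ge\nu .\tag{5.7}$$

**Step 2: approximating the Pimsner–Popa basis.** Let $Y=\max_i\|y_i\|$. Fix $\varepsilon>0$ with
$$q(2+4Y)\varepsilon<\sqrt{\nu/2},\tag{5.8}$$
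and take $\delta$ from Lemma 4.

By Kaplansky's density theorem, there are polynomials $y_i'$ in fermions smeared with functions in $C_c^\infty(-\pi/2,\pi/2)$ such that
$$\|y_i'\|\le Y,\qquad\|(y_i-y_i')\Omega\|\le\varepsilon.$$
We may take $y_i'$ to have the same parity as $y_i$.

Let $T_\ell$ be the unitary implementing the Möbius map $\theta\mapsto2\arctan\big(\frac\delta{2\ell}\tan\frac\theta2\big)$. It fixes $\Omega$, commutes with $P$, and conjugates $\mathcal F(\pi/2)$ into $\mathcal F(\delta/\ell)$. It transports test functions as half-densities.

Let $g\in C_c^\infty(-\pi/2,\pi/2)$, and let $g_\ell$ be its transport. Then $\ell^{-1/2}g_\ell(x/\ell)$ converges in $L^2$ to a function $G\in C_c^\infty(-\delta,\delta)$, namely the transport of $g$ by $\theta\mapsto\delta\tan(\theta/2)$. Hence, for every index $b$,
$$\|T_\ell\,\psi^b[g]\,T_\ell^*-\psi^b_\ell(\widehat G)\|\to0,\qquad\widehat G(p)=(2\pi)^{-1/2}\!\int G(x)e^{-ipx}dx .$$

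Now cut off the functions $\widehat G$ and use (5.5). For large $\ell$ we obtain
$$T_\ell\,y_i\,T_\ell^*=X_{i,\ell}+b_{i,\ell}+c_{i,\ell},\tag{5.9}$$
with the following properties:

- $X_{i,\ell}$ is a scaled polynomial.
- $b_{i,\ell}=T_\ell(y_i-y_i')T_\ell^*$ lies in $\mathcal F(\delta/\ell)$ and is even or odd. It satisfies $\|b_{i,\ell}\|\le2Y$ and $\|b_{i,\ell}\Omega\|\le\varepsilon$.
- $\|c_{i,\ell}\|\le\varepsilon$.

The functions occurring in $X_{i,\ell}$ have compact support. So there is a constant $\lambda$ such that every $X_{i,\ell}$ raises the energy by at most $\lambda\ell$.

**Step 3: removing many fermions.** Fix an integer $n$ with $n\nu p_0/4\ge\lambda+1$. Let $t$ be a positive integer, to be chosen in Step 4. Define the scaled polynomials
$$A_j=(\beta\ell)^{-1/2}\sum_{r/\ell\in\Sigma}e^{2\pi i(t+j)r/(\beta\ell)}\,\psi^a_r\qquad(1\le j\le n).$$
For large $\ell$, they satisfy $\{A_j,A_{j'}\}=0$ and $\{A_j,A_{j'}^*\}=\delta_{jj'}$. By (5.7), $\|A_j\phi\|^2\ge\nu$.

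For $S\subset\{1,\dots,n\}$, put
$$x_S=\prod_{j\in S}A_j\prod_{j\notin S}A_jA_j^* .$$
The operators $x_S^*x_S$ are the joint spectral projections of the commuting projections $A_j^*A_j$. Hence $\sum_Sx_S^*x_S=1$. So $\|x_S\phi\|^2$ is a probability distribution on subsets $S$, and the mean of $|S|$ is at least $n\nu$.

Call $S$ *large* if $|S|\ge n\nu/2$. Since $|S|\le n$ always,
$$\sum_{S\text{ large}}\|x_S\phi\|^2\ge\nu/2 .\tag{5.10}$$

Each $A_j$ lowers the energy by at least $p_0\ell$. Each $A_jA_j^*$ changes it by at most $\beta\ell$. For large $S$, the operator $x_S$ therefore lowers the energy by at least
$$(n\nu p_0/2-n\beta)\ell\ge(\lambda+1)\ell.$$
So $X_{i,\ell}x_S\phi$ lies in the range of $\Pi$. Since $X_{i,\ell}x_S$ is a scaled polynomial, Lemma 3 gives
$$\|PX_{i,\ell}\,x_S\phi\|\to0\qquad(S\text{ large}).\tag{5.11}$$

**Step 4: separating the two operations.** We have $A_j=\psi^a[g_j]$, where
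$$g_j(\theta)=(2\pi\beta\ell)^{-1/2}\sum_{r/\ell\in\Sigma}e^{ir(\theta+2\pi(t+j)/(\beta\ell))}.$$
Suppose $t\ge\beta\delta$ and $\ell$ is large. For $|\theta|\le\delta/\ell$, the geometric sum has modulus at most $\beta\ell/t$. So the restriction of $g_j$ to that interval has $L^2$ norm at most $\sqrt{\beta\delta}/t$.

Let $b\in\mathcal F(\delta/\ell)$ be even or odd. Its supercommutator with $A_j$ or $A_j^*$ then has norm at most $2\sqrt{\beta\delta}\,\|b\|/t$. Its supercommutator with $x_S$ has norm at most $4n\sqrt{\beta\delta}\,\|b\|/t$.

Fix $t\ge\beta\delta$ so large that $2^{n/2}\cdot4n\sqrt{\beta\delta}/t\le\varepsilon$. Using $\sum_Sx_S^*x_S=1$, and then Lemma 4, we obtain
$$\Big(\sum_S\|b_{i,\ell}\,x_S\phi\|^2\Big)^{1/2}\le\|b_{i,\ell}\phi\|+2Y\varepsilon\le(1+4Y)\varepsilon .\tag{5.12}$$

**Step 5: conclusion.** Conjugate (5.3) by $T_\ell$ and apply it to the vectors $x_S\phi$. By (5.9)–(5.12) and the triangle inequality,
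$$\sqrt{\nu/2}\ \le\ \sum_{i=1}^q\Big(\sum_{S\text{ large}}\|P\,T_\ell y_iT_\ell^*\,x_S\phi\|^2\Big)^{1/2}\ \le\ o(1)+q(2+4Y)\varepsilon .$$
This contradicts (5.8). Proposition 1 and Theorem B follow. ∎

## 6. Strong rationality

We return to the notation of §3, and put $F=F(\mathfrak q)$.

By bosonization, $F^{\rm ev}$ is the lattice VOA of the even sublattice $\Lambda$ of $\mathbb Z^{(\dim\mathfrak q)/2}$. In particular, it is strongly rational. The spaces $\mathfrak t_0$ and $\mathfrak t_1$ are rational with respect to $\Lambda$. Choose orthogonal bases of them inside $\Lambda$, and let $\Lambda_0,\Lambda_1$ be the lattices these bases span. Put
$$U_0=V_{\Lambda_1}\otimes\bigotimes_iL_{\kappa-n_i}(\mathfrak{sl}_{n_i}).$$
This algebra has the same conformal vector as the current algebra of $\mathfrak h$. By (3.1), $V(\mathbf n)=\operatorname{Com}(U_0,F^{\rm ev})$.

Consider the chain of unitary conformal subalgebras
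$$W_0=U_0\otimes V_{\Lambda_0}\otimes\bigotimes_iD_i\ \subset\ B=V_{\Lambda_1}\otimes V_{\Lambda_0}\otimes\bigotimes_iB_i\ \subset\ F^{\rm ev}.$$
By (R3), both inclusions of nets have finite index. The first is a tensor product of cofinite diagonal inclusions and identities. The second is a conformal extension of a completely rational net. The even subnet has index two in the fermion net.

So $W_0$ has finite index in $F$. The intermediate subalgebra $U_0\otimes V(\mathbf n)\supset W_0$ therefore has finite index too. By Theorem B, both are $C_2$-cofinite. Since $R_{X\otimes X'}=R_X\otimes R_{X'}$, the factors $V(\mathbf n)$ and $D_i$ are $C_2$-cofinite.

The algebra $U_0$ is a tensor product of lattice VOAs and affine VOAs at positive integer levels, so it satisfies the hypothesis of (R4). Its double commutant $U$ in $F^{\rm ev}$ is a conformal extension of $U_0$. It is unitary and of CFT type, hence simple. By (R4), $U$ is strongly rational.

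The commutant of $U$ is $V(\mathbf n)$, and $U$ equals its double commutant. Its conformal vector is a Sugawara vector, which is killed by $L_1$. By (R5), $V(\mathbf n)$ is strongly rational. This proves Theorem A(2).

For Corollary C, the case $s=1$ is trivial. For $s\ge2$, take $\mathbf n=(n,k_1,\dots,k_s)$. The coset in question is $D_0$, which we have just shown to be $C_2$-cofinite. Apply (R4) and (R5) in the same way to $L_{k_1+\dots+k_s}(\mathfrak{sl}_n)\subset B_0$. ∎

**Remark.** The preprint [OAI] shows that the module category of a simple unitary strongly rational VOA is braided equivalent to the category of finite-index sectors of its net. Theorem A(2) supplies this hypothesis for every $V(\mathbf n)$. Granting [OAI], Xu's list of irreducible representations of $\mathcal A(G(m,n,k))$ [X0, Theorem 4.7] is therefore also the complete list of simple $V(k,m,n)$-modules. Theorems A and B and Corollary C do not use [OAI].
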